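# Plane foliations with a rational first integral: bounds depending only on the degree

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

This paper studies foliations of $\mathbb P^2_{\mathbb C}$ all of whose leaves are algebraic, and asks what can be bounded in terms of their degree. A foliation of degree $d$ is given by a morphism $\mathcal O(1-d)\to T\mathbb P^2$ with isolated zeros. We call it *integrable* if it has a nonconstant rational first integral. Poincaré [16] asked for a bound on the degree of such an integral.

Under restrictions on the singularities, invariant curves were bounded by Cerveau and Lins Neto [3] and by Carnicer [2]. Soares [17] treated smooth invariant complete intersections in $\mathbb P^n$. In general there is no bound in terms of $d$, and Lins Neto [9] showed that there is none even when the analytic types of the singularities are fixed. The bounds of Pereira [14], Galindo and Monserrat [6], Pereira and Svaldi [15] and Vassiliadis [19] involve the genus of the leaves.

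Painlevé [13, pp. 216–217] had foreseen that the answer should be an alternative: either the first integral is under control, or the equation reduces to quadratures. Two modern conjectures make this expectation precise.

- Pereira and Svaldi [15, Conjecture 1.1] conjectured that the Zariski closure of the set of integrable foliations of degree $d$ consists of transversely projective foliations. They proved this for leaves of bounded genus.
- Cousin, Lins Neto and Pereira [4, §1.1] conjectured that an integrable foliation has an invariant curve of degree bounded in terms of $d$. They proved this in Kodaira dimension zero and one.

We prove both conjectures. They follow from a description of the algebraic families in which integrable foliations are Zariski dense.

The proof starts from a consequence of the Hodge index theorem: a member of the pencil of leaves cannot be cut into two pieces of large degree with small intersection. This is an elementary relative of inequalities of Zhang [20] and Moriwaki [12], which suggested it. Combined with Darboux's formula, it gives an integrating factor of bounded degree, unless a curve $Z$ of bounded degree occurs in the pencil with unbounded multiplicity. In that case the generic foliation of the family is defined by a formal closed form along $Z$. We then show that $Z$ supports a fibre of a second fibration, and this fibration produces a Riccati equation.

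## 2. Statement of results

Put $\mathrm{Fol}(d)=\mathbb P H^0(\mathbb P^2,T\mathbb P^2(d-1))$. A point of $\mathrm{Fol}(d)$ defines a foliation $\mathcal F$ of degree at most $d$, given in affine coordinates by a polynomial form $\omega$ of degree at most $d+1$. Let $\Sigma_d\subset \mathrm{Fol}(d)$ be the set of integrable points. Consider the following properties.

**(A)** There are a rational function $R\neq0$ and $m\in\{1,2,3,4,6\}$ such that $R^{1/m}\omega$ is closed.

**(B)** $\mathcal F$ is a pull-back of a Riccati equation. That is, it is defined by
$$dw-\big(r_0(u)+r_1(u)w+r_2(u)w^2\big)\,du,$$
where $u,w$ are algebraically independent rational functions on $\mathbb P^2$ and the $r_i$ are rational functions of one variable.

The *generic member* of an irreducible subvariety $T_0\subset\mathrm{Fol}(d)$ is the foliation given by its generic point over $k=\overline{\mathbb C(T_0)}$. As an abstract field, $k$ is isomorphic to $\mathbb C$.

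THEOREM I. *Let $T_0\subset \mathrm{Fol}(d)$ be an irreducible subvariety in which the integrable points are Zariski dense. Then the generic member of $T_0$ satisfies* (A) *or* (B).

COROLLARY. *For every $d$ there is an integer $N(d)$ such that every integrable foliation of degree $d$ satisfies* (A) *or* (B) *with all the rational functions involved of degree at most $N(d)$.*

A foliation is *transversely projective* if there are rational 1-forms $\omega_0,\omega_1,\omega_2$, with $\omega_0$ defining it, such that
$$d\omega_0=\omega_0\wedge\omega_1,\qquad d\omega_1=\omega_0\wedge\omega_2,\qquad d\omega_2=\omega_1\wedge\omega_2 .$$
It is *transversely affine* if one can take $\omega_2=0$.

THEOREM II. (i) *Every foliation in the Zariski closure $\overline{\Sigma_d}$ is transversely projective.*

(ii) *There is an integer $M(d)$ such that every foliation of degree $d$ in $\overline{\Sigma_d}$ has an invariant algebraic curve of degree at most $M(d)$.*

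*Example* 1. The first integrals $x^p/y^q$ define foliations of degree at most one, which satisfy (A) with $R=1/xy$ and $m=1$. Likewise, the members of each of Lins Neto's families share an integrating factor (see [4]), although their first integrals have unbounded degree.

*Example* 2. Alternative (B) cannot be omitted from the corollary. All solutions of the hypergeometric equation
$$x(1-x)u''+2n(2x-1)u'-n(3n+1)u=0$$
are polynomials. A nonzero solution has degree $n$ or $3n+1$. Its roots are simple, except that a root at $0$ or $1$ has multiplicity $2n+1$. So it has at least $n$ distinct roots.

The Riccati equation for $y=u'/u$ has degree bounded independently of $n$, and has the first integral $f=(u_1'-yu_1)/(u_2'-yu_2)$. Every level of $f$ contains a reduced curve of degree at least $n$. Under (A) we would have $R\,\omega^m=f^*\theta$ for an $m$-differential $\theta$ on $\mathbb P^1$. Since $\theta$ has a pole, $\deg R$ tends to infinity with $n$.

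## 3. Proof of Theorem I

We write $K_{\mathcal F}$ and $N_{\mathcal F}$ for the canonical and normal bundles of a foliation. For standard facts on foliated surfaces we refer to [1].

### 3.1. The pencil of an integrable foliation

Let $\mathcal F$ be an integrable foliation with nondegenerate singularities on a smooth projective rational surface $X$. Choose a first integral $f:X\dashrightarrow\mathbb P^1$ with irreducible general fibre, so that $\mathbb C(f)$ is algebraically closed in $\mathbb C(X)$. Write $F_b=\sum a_iC_i$ for the member of the pencil over $b$, and $F$ for a general member. The singular points are of two kinds.

- At a *saddle*, $f-b=x^{a_i}y^{a_j}$ in suitable local coordinates.
- At a *node* $\nu$, the foliation is given by $qx\partial_x+py\partial_y$ with $p,q$ coprime positive integers, and $f$ is a nonconstant rational function of $\zeta=x^p/y^q$. The invariant branches are the two axes and the curves $\zeta=c$, $c\ne0,\infty$.

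Let $\operatorname{ord}_\nu$ be the order at $\nu$ when $x,y$ have weights $q,p$. The branches $x=0$, $y=0$ and $\zeta=c$ have orders $q$, $p$ and $pq$.

Let $\tilde X\to X$ be the blow-up of the nodes with these weights. Then $\tilde X$ has quotient singularities, and $f$ becomes a morphism with connected fibres. Distinct components of a fibre meet on $\tilde X$ only at saddles. For divisors on $X$ and their strict transforms,
$$G\cdot G'=\tilde G\cdot\tilde G'+\sum_\nu\frac{\operatorname{ord}_\nu G\ \operatorname{ord}_\nu G'}{pq}.\tag{1}$$

A *part* of $F_b$ is a sum $G$ of some of its terms $a_iC_i$. Put
$$c(G)=\tilde G\cdot(\tilde F_b-\tilde G)=\sum a_ia_j,$$
where the sum is over the saddles at which a component $C_i$ of $G$ meets a component $C_j$ of $F_b-G$. Since $\tilde G\cdot\tilde F_b=0$,
$$G^2=-c(G)+\sum_\nu\frac{(\operatorname{ord}_\nu G)^2}{pq}.\tag{2}$$

If $\theta$ is a rational $m$-differential on $\mathbb P^1$, then $f^*\theta$ is a rational section of $(N^*_{\mathcal F})^{\otimes m}$, and
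$$\operatorname{ord}_{C_i}f^*\theta=a_i(\operatorname{ord}_b\theta+m)-m.\tag{3}$$
For $m=1$ this gives Darboux's formula
$$N_{\mathcal F}\sim 2F-\sum_b\,(F_b-F_b^{\rm red}).\tag{4}$$

LEMMA 1. *Let $H$ be very ample and $D=H\cdot F$. For every part $G\ne0,F_b$ of a member $F_b$,*
$$(H\cdot G)\,\big(H\cdot(F_b-G)\big)\le c(G)\,\big(D\,K_{\mathcal F}\cdot H+H^2\big).$$

*Proof.* Take $H$ smooth, irreducible, noninvariant and disjoint from the singular points. Let $B\to\mathbb P^1$ be a Galois closure of $f|_H$, of degree $n$. Let $X'$ be the normalization of $\tilde X\times_{\mathbb P^1}B$, with projection $\pi:X'\to\tilde X$. Then $\pi^*H=s_1+\dots+s_D$, where the $s_i$ are sections of $X'\to B$.

Near a point of $H$ there are coordinates in which $f-f(0)=x^a$. The base change has the form $f-f(0)=\tau^e$, and $a$ divides $e$ because it divides the ramification index of $f|_H$. So $X'$ consists locally of smooth sheets $x=\xi\tau^{e/a}$, with $\xi^a=1$, on which $(\tau,y)$ are coordinates. Hence the normal bundle of $s_i$ is the restriction of $-\pi^*K_{\mathcal F}$. It follows that
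$$-\sum_{i<j}(s_i-s_j)^2=-D\sum_i s_i^2+\Big(\sum_i s_i\Big)^2=n\,(D\,K_{\mathcal F}\cdot H+H^2).\tag{5}$$

Let now $e$ be the ramification index of $B$ over $b$, and put $c=c(G)>0$. For each of the $n/e$ points $\beta\in B$ over $b$, let $G_\beta$ be the part of $\pi^*\tilde G$ lying over $\beta$. By Galois symmetry, $G_\beta^2=-ec$ and $\pi^*H\cdot G_\beta=e\,H\cdot G$. Each number $s_i\cdot G_\beta$ is $0$ or $e$, so it equals $e$ for exactly $H\cdot G$ indices $i$.

Fix $i<j$ and put $\epsilon_\beta=(s_i-s_j)\cdot G_\beta/e$. The divisor $s_i-s_j+c^{-1}\sum\epsilon_\beta G_\beta$ has degree zero on the fibres. By the Hodge index theorem its square is nonpositive, which says that
$$-(s_i-s_j)^2\ge\frac ec\sum_\beta\epsilon_\beta^2 .$$
For each $\beta$, exactly $(H\cdot G)(H\cdot(F_b-G))$ pairs $i<j$ have $\epsilon_\beta=\pm1$. Summing over the pairs and using (5) proves the lemma. □

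### 3.2. Passing to a family

If the generic member of $T_0$ is integrable, it satisfies (A). Assume from now on that it is not. It then has finitely many invariant curves [8].

Reduce the singularities of the generic member, and spread the result over a smooth variety $T$ that is étale over $T_0$. After shrinking $T$ we have a smooth family of foliated rational surfaces $(X_t,\mathcal F_t)$, with a relatively very ample class $H$. The singular points form disjoint sections. The set $\Sigma\subset T$ of integrable parameters is Zariski dense.

A saddle-node of the generic member would persist on an open set, and a saddle-node has no meromorphic first integral. So all singularities are nondegenerate. After further blow-ups, étale base change and shrinking, we may assume the following.

- The invariant curves of the generic member form a relative simple normal crossing divisor $\Delta$, whose components have irreducible fibres.
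- At each singular point the ratio of the eigenvalues is an invertible function $\lambda$ on $T$. Either $\lambda$ is a negative rational constant, or $d\lambda$ vanishes nowhere.

Fix an ultrafilter on $\Sigma$ containing the traces of all nonempty Zariski open subsets of $T$. "Almost all $t$" means all $t$ in some set of the ultrafilter. Limits, boundedness and the symbols $O$, $o$, $\asymp$ refer to this ultrafilter. Thus a bounded integer depending on $t$ is constant for almost all $t$. A constructible condition that holds for almost all $t$ holds at the generic point. Divisor classes are compared in a basis of $\operatorname{Pic}X_t$ given by the blow-ups.

From here on, statements about the pencil concern almost all $t$, and we usually drop the index $t$. Degrees are measured with $H$. We record three facts.

*Invariant curves of bounded degree lie in $\Delta$.* Indeed, having another irreducible invariant curve of degree at most $n$ is a constructible condition, and it fails at the generic point. In particular $D=H\cdot F\to\infty$.

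*At each node, $\max(p,q)\to\infty$.* This holds because $\lambda$ is nonconstant there.

*The reducible or nonreduced members of the pencil have a bounded total number of components.* Each component of a reducible member contains a saddle, and (4) bounds the number of irreducible multiple members.

Call $F_b$ *thin* if $H\cdot F_b^{\rm red}=o(D)$. If $F_b$ is not thin, it has a component $C$ with $H\cdot C\asymp D$, whose multiplicity $m_b$ is necessarily bounded. Let $a_{\max}$ be the largest multiplicity in $F_b$. Since $c(m_bC)=O(a_{\max})$, Lemma 1 gives
$$H\cdot(F_b-m_bC)=O(a_{\max}).\tag{6}$$
Call such a member *tame* if $a_{\max}$ is bounded, and *mixed* otherwise. A member with bounded multiplicities is always tame. In a tame member all components except $C$ lie in $\Delta$, and
$$F_b-F_b^{\rm red}\equiv(1-1/m_b)\,F+O(1).\tag{7}$$

LEMMA 2. *If there is no mixed member, the generic foliation satisfies* (A). *If there is one, the generic foliation has no integrating factor algebraic over its function field.*

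*Proof.* Suppose there is no mixed member. Put $m_b=\infty$ for the thin members, and let $\chi=2-\sum_b(1-1/m_b)$. This number is constant for almost all $t$. By (4) and (7),
$$\chi D+\sum_{b\ \rm thin}H\cdot F_b^{\rm red}=O(1).$$
Hence $\chi=0$, and the thin members are supported on $\Delta$. The values $m_b>1$ therefore form one of the lists
$$(\infty,\infty),\ (2,2,\infty),\ (2,2,2,2),\ (3,3,3),\ (2,4,4),\ (2,3,6).$$
Take $m=1,2,2,3,4,6$ respectively, and let $\theta$ be an $m$-differential of order $-m(1-1/m_b)$ at each $b$. By (3), the divisor of $f^*\theta$ is supported on $\Delta$ and has bounded coefficients. So $f^*\theta=R\,\omega^m$ with $\deg R$ bounded, and $R^{1/m}\omega$ is closed. This is a constructible condition, so it holds for the generic member.

For the second assertion, suppose the generic member has an algebraic integrating factor. Its norm $R$ is a rational function such that $R^{1/m}\omega$ is closed for some $m$. After specialization, $R\,\omega^m$ has bounded divisor on $X_t$. It equals $f^*\theta$ for some $\theta$, because $R\,\omega^m/df^m$ is a first integral.

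If $F_b$ is mixed, applying (3) to a component of unbounded multiplicity gives $\operatorname{ord}_b\theta=-m$. Then the component of degree $\asymp D$ is a pole of $f^*\theta$, a contradiction. □

It remains to prove (B) when some member, say $F_0$, is mixed.

### 3.3. A formal closed form

By (6), the components of $F_0$ with multiplicity $\asymp a_{\max}$ lie in $\Delta$. Let $Z=C_1\cup\dots\cup C_r$ be a maximal union of such components that is connected through saddles. For almost all $t$, the curve $Z$ is the same subdivisor of $\Delta$, and the same singular points are nodes.

Each $C_i$ is smooth, so at a node on $C_i$ we may choose the linearizing coordinates with $C_i=\{x=0\}$. Let $Q$ be the symmetric matrix with $Q_{ii}=C_i^2$, and with $Q_{ij}$ the number of saddles in $C_i\cap C_j$ for $i\ne j$. Put $\mathbf a=(a_1,\dots,a_r)$. Formula (2) for $G=a_iC_i$ reads
$$(Q\mathbf a)_i=a_i\sum_{\nu\in C_i}\frac qp-{\sum}'_{i}\,a_j.\tag{8}$$
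Here $\sum'_i$ runs over the saddles at which $C_i$ meets a component $C_j$ outside $Z$. Those $a_j$ are $o(a_{\max})$.

It follows that each $q/p$ in (8) is bounded, so $p\to\infty$. Moreover, the positive vector $\ell=\lim \mathbf a/a_{\max}$ satisfies $Q\ell\ge0$.

Let $Y$ be obtained from $Z$ by separating the two branches at any node where two of its components cross. The map $Y\to X$ is Zariski locally an embedding. The corresponding formal completions glue to a connected smooth formal surface $\hat Y$, on which the $C_i$ have intersection matrix $Q$. This construction makes sense over $T$.

Call a singular point of the foliation *free* if it is a smooth point of $Y$, and let $Y^\circ$ be the complement of the free points in $Y$. For the generic member, each free point has a unique formal separatrix transverse to $Y$. Their sum $S$ is a Cartier divisor on $\hat Y$.

LEMMA 3. *Over $\mathbb C(T)$, the line bundle $N^*_{\mathcal F}(Y+S)$ on $\hat Y$ has a closed section $\eta$ with residue $1$ along $C_1$.*

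*Proof.* Fix $n$. Since $Y$ is invariant, the exterior derivative maps $N_{\mathcal F}^*(Y-nY)$ into $K_X(Y-nY)$. So closedness makes sense for sections over the proper scheme $nY$, and it is a linear condition on a finite-dimensional space.

This space depends only on $S\cap nY$. That jet of $S$ extends, as the unique invariant transverse jet, over the open subset of $T$ where no eigenvalue ratio belongs to $\{1,\dots,n\}$. On this open set, the existence of a closed section over $nY$ with residue $1$ along $C_1$ is a constructible condition.

For almost all $t$, the form $df/(a_1f)$ provides such a section. This is clear on $Y^\circ$ and at the free saddles. At a node, $df/f$ equals $(\text{const}+O(\zeta))\,d\zeta/\zeta$ along the punctured axis. Since $p\ge n$, we have $\zeta\equiv0$ modulo $x^n$ there, so the only further pole is a simple one along $y=0$.

Thus over $\mathbb C(T)$ the solutions on $nY$ form a nonempty finite-dimensional affine space for every $n$. The inverse limit of these spaces is nonempty. □

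We claim that $Q\ell=0$. The argument is the dimension count familiar from [7].

Suppose $Q\ell\neq0$. Then $Q$ has a positive eigenvalue, and the Perron–Frobenius theorem gives an effective divisor $A$ with support $Y$ and $A\cdot C_i>0$ for all $i$. Choose divisors $0=A_0<A_1<\cdots$, passing through all the multiples of $A$, such that each $A_{j+1}-A_j$ is a single component.

Let $\mathcal M$ be a line bundle on $\hat Y$. On the component $A_{j+1}-A_j$, the bundle $\mathcal M^n(-A_j)$ has at most $\text{const}\cdot n$ independent sections, and it has none once $j\ge\text{const}\cdot n$. Hence $h^0(\hat Y,\mathcal M^n)\le\text{const}\cdot n^2$.

Counting monomials, we see that any three quotients of sections of line bundles on $\hat Y$ are algebraically dependent. Apply this to the two affine coordinates of $\mathbb P^2$ and to $\eta/\omega$. We obtain an algebraic integrating factor, contrary to Lemma 2. This proves the claim.

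By (8), it follows that $q/p\to0$ for every branch of $Z$ at a node. Two crossing branches have reciprocal values of $q/p$, so $Y=Z$. Thus $Q$ is the intersection matrix of $Z$ on $X$. It is negative semidefinite, with kernel spanned by $\ell$. Rescale $\ell$ to a primitive integer vector and put
$$L=\sum\ell_iC_i .$$
Then $L$ is nef and $L^2=0$. Pairing (8) with $\ell$ gives
$$\sum_i\ell_i\,a_i\sum_{\nu\in C_i}\frac qp=\sum_i\ell_i\,{\sum}'_i\,a_j.\tag{9}$$
The right side is positive, because $Z$ is not the whole support of $F_0$. So *$Z$ contains a node*.

### 3.4. The case in which $L$ moves

LEMMA 4. *If there is $n$ such that $h^0(X_t,nL)\ge2$ for almost all $t$, then the generic foliation satisfies* (B).

*Proof.* The hypothesis passes to the generic member, and we work over $k$. Then $Z$ is the support of the fibre $x=0$ of a morphism $x:X\to\mathbb P^1$ with connected fibres. Let $V$ be its generic fibre and $K=k(X)$.

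Choose $y\in K$ transcendental over $k(x)$. Define $\mathcal F$ by $dy-g\,dx$, and put $v=\partial_x+g\partial_y$. By Grothendieck's existence theorem, $\eta=\mu\,(dy-g\,dx)$ with $\mu\ne0$ in the function field of $V$ over $k((x))$. Closedness means $v(\mu)+g_y\mu=0$.

We use Painlevé's idea of a curve of constants [13]. Embed $k((x))$ in a saturated differentially closed field $\mathbb U$ of larger cardinality, with field of constants $\mathcal C$. The group $\mathcal G$ of differential automorphisms of $\mathbb U$ over $k(x)$ has fixed field $k(x)$ (see [11]). It acts on $\mathbb K=\mathbb U(V)$, commutes with $v$ and $\partial_y$, and has fixed field $K$.

Let $I\subset\mathbb K$ be the kernel of $v$. The fields $I$ and $\mathbb U$ are linearly disjoint over $\mathcal C$. So either $I=\mathcal C$, or $I$ is the function field of a curve over $\mathcal C$.

*Suppose $I=\mathcal C$, or the curve has positive genus.* In the first case put $R=\mu$ and $m=1$. In the second, write the Wronskian of a basis of the holomorphic differentials of the curve as $\theta\,dh^m$ with $\theta,h\in I$, and put $R=\theta h_y^m$. In both cases $v(R)+mg_yR=0$, and $\mathcal G$ preserves the line $\mathcal CR$. Hence the closed form
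$$\omega_1=\frac{dR}{mR}=-g_y\,dx+\frac{R_y}{mR}\,(dy-g\,dx)$$
has coefficients in $K$, and $\mathcal F$ is transversely affine.

By the structure theorem of Cousin and Pereira ([5], see also [4, Theorem 2.2]), a transversely affine foliation on a projective manifold either is defined by a closed rational form on a generically finite cover, or is the pull-back of a Riccati foliation by a rational map. Lemma 2 excludes the first possibility. In the second, the map is dominant since $\mathcal F$ is not integrable, and the base curve is rational since $X$ is. This is (B).

*Suppose $I=\mathcal C(h)$.* The field $E=\mathbb U(h)$ is stable under $\mathcal G$, and $\mathbb K/E$ is finite. Put $E_0=E\cap K$. The minimal polynomial over $E$ of any element of $K$ is $\mathcal G$-invariant, so its coefficients lie in $E_0$. Hence $\mathbb K/E_0\mathbb U$ is finite. Applying the same remark to a primitive element of this extension, chosen in $K$, gives $E=E_0\mathbb U$.

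So $E_0$ is a function field of genus zero over $k(x)$, and $E_0=k(x,w)$ by Tsen's theorem. As $w$ is a Möbius transform of $h$ over $\mathbb U$, the derivative $v(w)$ is a polynomial of degree at most two in $w$. Its coefficients lie in $\mathbb U$ and are $\mathcal G$-invariant, so they lie in $k(x)$. This is (B). □

### 3.5. Why $L$ must move

To finish the proof of Theorem I we derive a contradiction from the following assumption:
$$\text{for every } n\ge1,\quad h^0(X_t,nL)=1\ \text{ for almost all } t.\tag{$*$}$$
The first step carries $\eta$ back to the integrable members.

LEMMA 5. *For almost all $t$ there are a meromorphic function $w$ on a connected neighbourhood $U$ of $Z$ in $X_t$ and a rational function $\varphi$ such that $f=\varphi(w)$ and:*

(i) *$w$ is holomorphic and vanishes at every point of $Z$ other than the nodes;*

(ii) *at each node on $Z$ there are linearizing coordinates in which $Z=\{x=0\}$, $\Delta\subset\{xy=0\}$ and $w=\text{const}\cdot\zeta^{e}$, with $e=e(\nu)\ge1$.*

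*Proof.* Let $\Lambda=\mathbb C[[\varepsilon]]$. Choose an arc $\operatorname{Spec}\Lambda\to T$ centred at $t$ which hits the generic point of $T$, and along which every nonconstant eigenvalue ratio has nonzero derivative at $\varepsilon=0$. Then $\eta$ is defined over $\mathbb C((\varepsilon))$. Its residues along the $C_i$ are constants. At a corner of $Z$ their ratio is, up to sign, the ratio of the eigenvalues. So they are units of $\Lambda$, and they reduce to $a_i/a_1$.

*Linearization at a node.* Take a local vector field over $\Lambda$ with linear part $x\partial_x+\lambda y\partial_y$, where $\lambda(0)=p/q>1$. All denominators in the formal linearization are units of $\Lambda$, except $\lambda-p$ when $q=1$. In that case we reach the normal form
$$x\partial_x+(\lambda y+\gamma x^p)\partial_y,\qquad\gamma\in\Lambda.$$
Since the singularity is a node for $\varepsilon=0$, we have $\gamma(0)=0$. Since $\lambda-p$ has a simple zero, the substitution $y\mapsto y+\gamma x^p/(\lambda-p)$ is defined over $\Lambda$, and it linearizes the field.

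As $\lambda$ is nonconstant, the only separatrices over $\mathbb C((\varepsilon))$ are the axes, and the only formal first integrals are constants. So $Z=\{x=0\}$ and $\Delta\subset\{xy=0\}$, and $\eta$ is a unit of $\Lambda$ times
$$\frac{dx}x-\frac{dy}{\lambda y}.$$
Modulo $\varepsilon$ these coordinates converge, by the Poincaré–Dulac theorem.

*Reduction of $\eta$.* Let $C_i^\circ$ be $C_i$ minus the singular points. On the affine scheme $nC_i^\circ$, the form $\eta$ is a power of $\varepsilon$ times a section defined over $\Lambda$. Laurent expansion at any puncture is injective modulo $\varepsilon$. So $\eta$ is defined over $\Lambda$ along $C_i^\circ$, to all orders, as soon as its expansion at one puncture has coefficients in $\Lambda$.

This applies to a component containing a node. If it applies to $C_i$, then the power series of $\eta$ at a corner $C_i\cap C_j$ has coefficients in $\Lambda$, so it applies to $C_j$. By connectedness it applies to all components. The corners of the special fibre have codimension two in the Cohen–Macaulay scheme $nY^\circ_\Lambda$, so $\eta$ is defined over $\Lambda$ along all of $Y^\circ$.

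Reduce $a_1\eta$ modulo $\varepsilon$. We get a closed formal form $h\,df/f$, where $h$ is a formal function along $Y^\circ$, equal to $1$ on $Y^\circ$. At a node on $C_i$ this form is $(a_i/p)\,d\zeta/\zeta$, and $a_i/p$ is an integer. There both $h$ and $f$ are rational functions of $\zeta$. They therefore satisfy a nontrivial polynomial relation, which holds along the whole connected curve $Y^\circ$. Being algebraic, $h$ converges.

*Construction of $w$.* The form $(h-1)\,df/f$ is closed and holomorphic near $Y^\circ$, and it restricts to zero on $Y^\circ$. Its local primitives vanishing on $Y^\circ$ glue to a function $\psi$. Put $u=f\exp\psi$, a first integral near $Y^\circ$.

Near a node, $u$ is a constant times $\zeta^{a_i/p}$. Near a free saddle, where $f=x^{a_i}y^{a_j}$, the Laurent expansion of $u$ contains only monomials whose exponents are positive multiples of $(a_i,a_j)$. So $u$ extends holomorphically across the saddle. Thus $u$ is meromorphic on a neighbourhood $U$ of $Z$.

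Restricting to one node embeds $\mathbb C(f,u)$ in $\mathbb C(\zeta)$ as a subfield containing a power of $\zeta$. Such a subfield is generated by a power of $\zeta$. Hence $\mathbb C(f,u)=\mathbb C(w)$ with $w^j=u$ for some $j\ge1$. This $w$ has the required properties. □

We will use Totaro's theorem [18, Theorem 2.1]: on a smooth complex projective variety, three or more pairwise disjoint connected effective divisors with proportional cohomology classes are rational multiples of fibres of a morphism onto a curve.

LEMMA 6. *Under $(*)$ we have $\deg\varphi\le2$. Moreover, let $C\not\subset Z$ be a component of $F_b$ meeting $Z$, and let $c\in\varphi^{-1}(b)$. Then $C$ has a branch at a point of $Z$ along which $w=c$.*

*Proof.* Put $\delta=\deg\varphi$. The equation $\varphi(z)=f$ is irreducible over $\mathbb C(X)$, since $\mathbb C(f)$ is algebraically closed in $\mathbb C(X)$. Let $\pi:X'\to X$ be the normalization in its splitting field, and let $w_1,\dots,w_\delta$ be the roots. The map $\pi$ is branched only along invariant curves.

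On each connected component of $\pi^{-1}(U)$, the function $\pi^*w$ equals one of the $w_i$. Every root occurs, by Galois transitivity. Each component maps onto $U$, so $\pi^{-1}(Z)$ has at least $\delta$ connected components. The corresponding pieces of $\pi^*L$ are nef, of square zero and pairwise disjoint. By the Hodge index theorem they are numerically proportional.

Suppose $\delta\ge3$. Totaro's theorem, applied on a resolution of $X'$, shows that $\pi^*L$ has Iitaka dimension one, and hence so does $L$. So some $nL$ is a fibre of a fibration $\rho:X\to\mathbb P^1$. We must bound $n$.

Let $X'\xrightarrow{\rho'}\Gamma\to\mathbb P^1$ be the Stein factorization of $\rho\circ\pi$. The cover $\Gamma\to\mathbb P^1$ is Galois, say of degree $\kappa$. The reduced preimage $P\subset\Gamma$ of $\rho(Z)$ has at least three points, so $\deg(K_\Gamma+P)>0$. If $\kappa_j$ are the ramification indices over the other points of $\mathbb P^1$, it follows that
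$$\deg(K_\Gamma+P)=\kappa\Big(\sum_j(1-1/\kappa_j)-1\Big)\ge\kappa/6 .$$

A local vector field defining $\mathcal F$ is tangent to the branch curves and to $Z$. It therefore lifts to a regular vector field on the smooth locus of $X'$, tangent to $\pi^{-1}(Z)$. Contraction with it gives a morphism $\rho'^*(K_\Gamma+P)\to\pi^*K_{\mathcal F}$. This morphism is nonzero, because $\mathcal F$ has a node and so is not the fibration $\rho$. Intersecting with $\pi^*H$ yields
$$n\,L\cdot H\le6\,K_{\mathcal F}\cdot H .$$
So $n$ is bounded, contrary to $(*)$. Thus $\delta\le2$.

The second assertion is clear if $\delta=1$. If $\delta=2$, then $\pi^*L=L_1+L_2$, with $\pi^*w=w_i$ near $L_i$. A component $C'$ of $\pi^{-1}(C)$ meets $L_1+L_2$, hence meets both $L_i$, as they are proportional. The functions $w_1,w_2$ are constant on $C'$, and their values make up $\varphi^{-1}(b)$. The required branches are the images of branches of $C'$ at $L_1$ and $L_2$. □

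LEMMA 7. *Assume $(*)$. Suppose that the components of $F_b$ that are outside $Z$ but meet $Z$ have bounded multiplicities. Then all components of $F_b$ outside $Z$ have bounded multiplicities.*

*Proof.* Suppose the largest multiplicity $a$ outside $Z$ is unbounded. Among the components outside $Z$ with multiplicity $\asymp a$, take a maximal union $Z'$ connected through saddles. Let $G$ be the part of $F_b$ supported on $Z'$. By hypothesis $Z'$ is disjoint from $Z$. Hence $c(G)=o(a^2)$, and by the Hodge index theorem the intersection matrix of $Z'$ is negative semidefinite.

Now (2) gives $G^2=o(a^2)$, and $(\operatorname{ord}_\nu Z')^2/pq\to0$ at every node. So $Z'$ has at most one branch at each node, and that branch is an axis. Applying (2) to the components of $Z'$ shows that its intersection matrix is bounded, hence constant for almost all $t$. The matrix is degenerate, since $G^2=o(a^2)$. Its kernel is thus spanned by an effective divisor $L'$ with support $Z'$ and bounded coefficients. By the Hodge index theorem, $L'$ is proportional to $L$.

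Each component $C$ of $Z$ or $Z'$ has at worst normal crossings. So $N_{\mathcal F}\cdot C-C^2$ is the number of singular points of $\mathcal F$ at smooth points of $C$ [1, Chapter 2]. Hence $N_{\mathcal F}\cdot L'$ is bounded. Using $Z\cdot L=0$, we also get
$$N_{\mathcal F}\cdot L=\sum_i\ell_i\,\#\{\text{free points on }C_i\}>0 .$$
Since $X$ is rational, the disjoint divisors $(N_{\mathcal F}\cdot L)\,L'$ and $(N_{\mathcal F}\cdot L')\,L$ are linearly equivalent. This contradicts $(*)$. □

*End of the proof of Theorem* I. Call $b\in\mathbb P^1$ *bad* if $\varphi^{-1}(b)\subset\{0,\infty\}$, and *good* otherwise. Let $\delta_b\in\{1,2\}$ be the ramification index of $\varphi$ over $b$.

By Lemma 5, a branch at a point of $Z$ along which $w=c\ne0,\infty$ passes through a node and does not lie in $\Delta$. The function $w-c$ vanishes simply along it. So by Lemma 6, for good $b$, every component of $F_b$ that is outside $Z$ but meets $Z$ has multiplicity $\delta_b$.

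If moreover $b\ne0$, Lemma 7 shows that $F_b$ is tame. It contains such a branch, since $Z$ contains a node. That branch lies on its only component outside $\Delta$, so $m_b=\delta_b$.

*Case* 1: *$0$ is bad.* Put
$$\chi=2-\sum_{b\ \rm good}(1-1/\delta_b)-\#\{\text{bad points}\}.$$
By the Riemann–Hurwitz formula, $\chi\deg\varphi=2-\#\varphi^{-1}(\text{bad points})\ge0$. By (4) and (7),
$$\chi D+\sum_{b\ \rm bad}H\cdot F_b^{\rm red}=O(1).$$
So $F_0^{\rm red}$ has bounded degree. This is impossible, since $F_0$ is mixed.

*Case* 2: *$0$ is good.* As $\varphi(0)=0$, we have $\deg\varphi=2$ and $\delta_0=1$. At a node on $C_i$ we then have $a_i=ep$, with $e=e(\nu)$. The $a_j$ on the right of (9) equal $1$, so $eq$ is bounded at every node on $Z$.

For $b\neq0$, a component of $F_b$ can meet $Z$ only at a node, and then its multiplicity is at most $2eq$. By Lemma 7, all components outside $Z$, in all members, have bounded multiplicity. So every $F_b$ with $b\ne0$ is tame. Also, every node lies on $Z$, because one of its axes has multiplicity at least $\max(p,q)$.

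Let $W$ be the part of $F_0$ supported on $Z$. Let $G$ be the part made of the components disjoint from $Z$. Then $c(G)$ is bounded, while $H\cdot(F_0-G)\ge H\cdot W\to\infty$. The two factors on the left in Lemma 1 have sum $D$, so the smaller one is bounded. Thus $G$ has bounded degree. The remaining components of $F_0$ have multiplicity one, so $F_0-F_0^{\rm red}\equiv W+O(1)$.

By (8), $Q\mathbf a$ is bounded. Hence $W-\alpha L$ has bounded coefficients for some $\alpha\to\infty$. Now (4) and (7) give
$$\chi F\equiv W+O(1)\equiv\alpha L+O(1),\qquad\chi=2-\sum_{b\ne0}(1-1/m_b),\tag{10}$$
where $\chi$ is constant for almost all $t$.

At each node $\operatorname{ord}_\nu F=2epq$ and $\operatorname{ord}_\nu W=epq$. So (1) gives
$$F^2=2\,F\cdot W,\qquad F\cdot C_i=\sum_{\nu\in C_i}2eq=O(1),\qquad F\cdot L\ge1 .$$
In particular $F^2=2\alpha\,F\cdot L+O(1)$. The class $\chi F-\alpha L$ is bounded by (10), and its square is
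$$2\chi(\chi-1)\,\alpha\,F\cdot L+O(1).$$
Hence $\chi=0$ or $\chi=1$. If $\chi=0$, then (10) says that $W$ has bounded degree, which is false. If $\chi=1$, it says that $F_0-W$ has bounded degree. This is also false, since $F_0-W$ contains the component of degree $\asymp D$.

So $(*)$ fails, and Lemma 4 applies. Theorem I is proved. □

## 4. Proof of the corollary to Theorem I

We prove that a common bound exists for every subset $\Sigma'\subset\Sigma_d$, by induction on the dimension of its Zariski closure.

Theorem I applies to each irreducible component $T_0$ of that closure. For fixed $n$, the condition that (A) or (B) holds with functions of degree at most $n$ is constructible. For some $n$ it holds at the generic point of $T_0$, and hence on a nonempty open subset of $T_0$. The points of $\Sigma'$ outside these finitely many open sets have a closure of smaller dimension, so the induction hypothesis applies to them. □

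## 5. Proof of Theorem II

Let $\mathcal F$ be given by $\omega_0=dy-g\,dx$, and put $v=\partial_x+g\partial_y$. The usual gauge transformations (see [10]) bring any projective triple for $\mathcal F$ to the form
$$(\omega_0,\ -g_y\,dx,\ -g_{yy}\,dx+s\,\omega_0).$$
Such a triple always satisfies the first two structure equations. The third one reads
$$v(s)+2g_ys+g_{yyy}=0.\tag{11}$$
So $\mathcal F$ is transversely projective if and only if (11) has a rational solution. The Schwarzian derivative $\{h;y\}$ of any local first integral $h$ is a local solution of (11).

Both (A) and (B) imply that $\mathcal F$ is transversely projective. For (A), take the triple $(\omega,\,dR/mR,\,0)$. For (B), take $s=0$ in the coordinates $(u,w)$.

Let $t_0$ belong to an irreducible component $T_0$ of $\overline{\Sigma_d}$. By Theorem I, the generic member of $T_0$ is transversely projective.

(i) Choose affine coordinates in which the foliation at $t_0$ is not $dx=0$. Take a formal arc in $T_0$, centred at $t_0$, which hits the generic point. After a ramified reparametrization, (11) has a solution $s\in\mathbb C((\varepsilon))(x,y)$. The function $g$ has no pole along $\varepsilon=0$.

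If $s$ has no pole along $\varepsilon=0$, its reduction solves (11) at $t_0$. Otherwise its leading coefficient $s_0\ne0$ solves $v(s_0)+2g_ys_0=0$ at $t_0$. Then $s_0^{1/2}\omega_0$ is closed, and (A) holds. In both cases the foliation at $t_0$ is transversely projective.

(ii) We first recall why a transversely projective foliation of $\mathbb P^2$ has an invariant algebraic curve (compare [10]). Let $s$ be a rational solution of (11). Near a regular point, take a submersive first integral $u$. Then
$$s-\{u;y\}=\sigma(u)\,u_y^2$$
for a meromorphic function $\sigma$ of one variable. A pole of $\sigma$ gives a piece of leaf contained in the line at infinity or in the polar curve of $s$ or $g$, and hence an invariant algebraic curve.

If no such pole occurs anywhere, the solutions of $\{h;u\}=\sigma(u)$ are local meromorphic first integrals which agree up to Möbius transformations. The complement of the singular set is simply connected, so they give a global meromorphic first integral on it. This function extends across the singular points and is rational, and its levels are invariant curves.

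Thus the generic member of $T_0$ has an invariant curve, say of degree $n$. In homogeneous coordinates, the condition that some nonzero form $P$ of degree $n$ divides its derivative along the vector field is closed in $\mathrm{Fol}(d)$. It therefore holds at every point of $T_0$. At a point with isolated zeros, the curve $P=0$ is invariant by the foliation. Take for $M(d)$ the largest $n$ over the finitely many components of $\overline{\Sigma_d}$. □

*Remark* 1. The constants $N(d)$ and $M(d)$ come from Noetherianity, and the proof does not estimate them.

*Remark* 2. The argument needs the whole pencil of leaves. It does not bound the degree of an isolated invariant curve of a nonintegrable foliation.
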